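\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}

\title{The integral Hodge conjecture fails for Weil classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a very general abelian variety of Weil type over a CM field $K$, whose
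first homology has dimension $2n$ over $K$. In codimension $n \ge 2$ it carries
Hodge classes, the Weil classes, which do not come from divisors. Markman
proved that these are algebraic over $\Q$ on split sixfolds. We show that the
corresponding statement over $\Z$ is false for every $K$, every $n \ge 3$ and
every discriminant: after an isogeny there is an integral Weil class with no
algebraic odd multiple. For split sixfolds over $\Q(\sqrt{-3})$ we show that
our obstruction is sharp at the prime 2.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a CM field, let $V$ be a $K$-vector space of dimension $2n$, and let
$H$ be a hermitian form on $V$ of signature $(n,n)$ at every infinite place. A
lattice $\Lambda \subset V$ gives a family of abelian varieties
\begin{displaymath}
X_t(\Lambda)=(V_\R/\Lambda,\, J_t), \qquad t \in D,
\end{displaymath}
of dimension $g=n[K:\Q]$, where $D$ is the symmetric domain of $H$ (see
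\S\ref{s:family}). These are the abelian varieties of \emph{Weil type}.
Changing $\Lambda$ changes $X_t(\Lambda)$ by an isogeny. The \emph{Weil
classes} are the alternating forms
\begin{displaymath}
\lambda \circ \det \;\in\; \bw^{2n}_\Q V^* = H^{2n}(X_t(\Lambda),\Q),
\qquad \lambda \in \Hom_\Q(K,\Q),
\end{displaymath}
where $\det$ is the determinant in a $K$-basis of $V$. They are Hodge classes
for every $t$. For $n \ge 2$ and $t$ very general, the non-zero ones are not
polynomials in divisor classes \cite{weil,vG,MZ}.

Weil proposed these classes as a test of the Hodge conjecture. With rational
coefficients the test has been passed in several cases with $K$ imaginary
quadratic. Sixfolds with $H$ split were treated by Schoen \cite{schoen1,schoen2}
for $\Q(\sqrt{-3})$, by Koike \cite{koike} for $\Q(\sqrt{-1})$, and by Markman
\cite{markman} in general. Markman's theorem also covers all fourfolds, and the
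preprint \cite{eight} treats split eightfolds.

From now on \emph{algebraic} means a $\Z$-linear combination of classes of
subvarieties. Engel, de Gaay Fortman and Schreieder \cite{EGS} showed that an
integral Hodge class on an abelian variety need not be algebraic, and Engel and
Schreieder \cite{ES} obtained further divisibility constraints. Their
counterexamples are the minimal classes $[\Theta]^k/k!$, which are rational
polynomials in divisors. To our knowledge it has remained open whether integral
Weil classes are algebraic. We answer this in the negative.

\begin{theorem}[Main theorem]
\label{main}
Let $K$ and $(V,H)$ be as above, with $n \ge 3$. There is a lattice
$\Lambda \subset V$ such that, for very general $t$, the abelian variety
$X_t(\Lambda)$ has an integral Weil class no odd multiple of which is algebraic.
\end{theorem}

In particular, the theorems on sixfolds and eightfolds just quoted fail over
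$\Z$. The failure cannot be blamed on the minimal classes, because it persists
when all rational polynomials in divisors are admitted. The precise statement is
as follows.

\begin{theorem}
\label{main2}
Let $n \ge 3$, let $\cO$ be an order in $K$ and let $\omega \in \cO$ satisfy
$\omega \ne \bar\omega$. Then $V$ has a $K$-basis, with $\cO$-span $\Lambda$
and determinant $\det$, which has the following property. Let $t$ be very
general and let $\lambda \in \Hom(\cO,\Z)$. If $\lambda \circ \det$ is the sum
of an algebraic class on $X_t(\Lambda)$ and a rational polynomial in divisor
classes, then
\begin{displaymath}
\lambda\big(\omega(1+\omega)^3\,\cO\big) \subset 2\Z .
\end{displaymath}
\end{theorem}

The classes $\lambda \circ \det$ with $\lambda \in \Hom(\cO,\Z)$ are exactly the
integral Weil classes. So Theorem~\ref{main} follows once we have a pair
$(\cO,\omega)$ with $\omega(1+\omega)^3 \notin 2\cO$. Take $\cO=\Z+2\cO_K$ and
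$\omega=2a$, where $a \in \cO_K \setminus \cO$ and $a \ne \bar a$. Then
$\omega^2 \in 2\cO$ and $\omega \notin 2\cO$, as required.

\begin{remark}
\label{r:max}
If 2 is not totally split in $K$, one can use $\cO=\cO_K$ instead. Choose
$\omega$ to be a uniformizer at a ramified prime over 2, or to have residue
different from 0 and 1 at some prime over 2. If $K$ has no prime of norm 2, then
$\omega(1+\omega)$ can be chosen prime to 2. In that case \emph{every}
algebraic Weil class on $X_t(\Lambda)$ is divisible by 2.
\end{remark}

By keeping track of the prime 2 in Schoen's construction, we obtain a converse
in the smallest case. It also shows that the choice of lattice matters.

\begin{theorem}
\label{main3}
Let $K=\Q(\sqrt{-3})$, let $n=3$ and let $H$ be split. There are
$\cO_K$-lattices $\Lambda \subset \Lambda'$, of index 4, such that for very
general $t$:
\begin{itemize}
\item[(a)] Every integral Weil class on $X_t(\Lambda')$ has an algebraic odd
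multiple.
\item[(b)] An integral Weil class on $X_t(\Lambda)$ has an algebraic odd
multiple if and only if it is divisible by 2.
\end{itemize}
\end{theorem}

The proof of Theorem~\ref{main2} attaches a number in $\R/\Z$ to a cycle and a
suitable real subtorus of dimension $2n-1$. This is a version of the harmonic
volume of B.~Harris \cite{harris}, or of a differential character \cite{CS}. For
the tori we use, the number is constant in moduli. We show this by the method of
Green and Voisin \cite{green}, \cite[Ch.~7]{voisin}; related methods were applied
to generic abelian varieties by Nori and Fakhruddin (see \cite{fakh}). The number
also tends to zero at a cusp where the torus collapses, so it vanishes. A
relation among twelve such tori then gives the theorem. Playing several
degenerations against one another is central in \cite{EGS} as well. There it is
done through curves and matroids, neither of which is used here.

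\subsection{Improving Theorem~\ref{main}}

Two questions are left open.
\begin{itemize}
\item We do not know whether the theorem holds for $n=2$. The only step which
fails there is the estimate in Lemma~\ref{l:kostant}. For $n=1$ the Weil classes
are divisor classes, and the integral ones are algebraic.
\item We obtain no divisibility by 4 or by odd primes, and our criterion,
Proposition~\ref{p:integral}, cannot give any. Indeed, if $c$ is a chain as in
that proposition then $c+[-1]_*c$ is a cycle. So $2\int_c\gamma \in \Z$ for
every integral class $\gamma$.
\end{itemize}

\section{Background}

\subsection{The family}
\label{s:family}

We take $H$ to be linear in the first variable. Fix a non-zero $\xi \in K$ with
$\bar\xi=-\xi$ and put $\theta(x,y)=\Tr_{K/\Q}(\xi H(x,y))$. The domain $D$
parametrizes the $K$-linear complex structures $J_t$ on $V_\R$ for which
$\theta(x,J_ty)$ is symmetric and positive definite. We write $\|\cdot\|_t$ for
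the resulting Euclidean norm on $V_\R$, and for the induced norms on
multivectors and forms. The group
\begin{displaymath}
G=\mathrm{SU}(V_\R,H) \cong \mathrm{SU}(n,n)^{[K:\Q]/2}
\end{displaymath}
acts transitively on $D$, and $\|ax\|_{at}=\|x\|_t$ for $a \in G$. Because the
signature is $(n,n)$, each $J_t$ lies in $\Lie G$.

We have $V_\C=\bigoplus_\sigma V_\sigma$, where $\sigma$ runs over the
embeddings of $K$ in $\C$. The form $H$ puts $V_\sigma$ and $V_{\bar\sigma}$ in
duality. The group $G_\C$ has one factor $\mathrm{SL}(V_\sigma)$ for each pair
$\{\sigma,\bar\sigma\}$.

Fix $\Lambda$ and put $M=V_\R/\Lambda$. We identify cohomology classes on $M$
with constant forms. The product $\cX=M \times D$ has a complex structure for
which the fiber over $t$ is $X_t(\Lambda)$ and the slices $\{x\} \times D$ are
complex submanifolds. Hence:
\begin{equation}
\label{e:linear}
\text{the differential of $\cX \to M$ is $J_t$-linear at each point over $t$.}
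\end{equation}
Let $\Gamma$ be a sufficiently small congruence subgroup of the stabilizer of
$\Lambda$ in $G$. It is a torsion-free lattice in $G$. The quotient
$S=\Gamma \backslash D$ is a smooth quasi-projective variety, and
$\Gamma \backslash \cX \to S$ is a projective abelian scheme.

\subsection{Hodge degrees}

Let $E$ be a finite dimensional real representation of $G$. Write
$E^p_t \subset E_\C$ for the subspace on which $J_t \in \Lie G$ acts by $-2ip$,
and call $p$ the \emph{degree}. Thus $V_\R$ has degrees $\pm\frac12$, and a form
of type $(r,s)$ has degree $(r-s)/2$. The spaces
$F^p_t=\bigoplus_{q \ge p}E^q_t$ form holomorphic subbundles of the trivial
bundle on $D$, with $dF^p \subset F^{p-1} \otimes \Omega^1$. So $d$ induces
complexes of homogeneous vector bundles
\begin{equation}
\label{e:koszul}
0 \to \gr^p \to \gr^{p-1} \otimes\, \Omega^1 \to \gr^{p-2} \otimes\, \Omega^2 .
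\end{equation}
The holomorphic tangent space to $D$ at $t$ is $\mathfrak n=(\Lie G)^{-1}_t$. The
fiber of \eqref{e:koszul} at $t$ computes the degree $p$ parts of the Lie algebra
cohomology groups $H^0(\mathfrak n,E_\C)$ and $H^1(\mathfrak n,E_\C)$; see
\cite{zucker}.

\begin{lemma}
\label{l:inv}
An element of $E$ which has degree zero for all $t$ in a non-empty open subset
of $D$ is fixed by $G$.
\end{lemma}

\begin{proof}
By analytic continuation it is killed by every $J_t$. The $J_t$ span an ideal of
$\Lie G$ which projects non-trivially to each simple factor. So they span
$\Lie G$, and $G$ is connected.
\end{proof}

\subsection{Chains on a torus}

A \emph{chain} is a finite $\Z$-linear combination of smooth simplices in $M$.
We identify two chains when they define the same current. We write $c*c'$ for
the image of $c \times c'$ under addition. For $v \in \Lambda$ let $T(v)$ be the
loop $s \mapsto sv$, $0 \le s \le 1$, and put
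\begin{displaymath}
T(v_1,\dots,v_r)=T(v_1)*\dots*T(v_r).
\end{displaymath}
This cycle has class $v_1 \wedge \dots \wedge v_r$. It changes sign when two of
the $v_i$ are exchanged or one is negated. Let $\Delta(v,v')$ be the image of
the triangle with vertices $0$, $v$, $v+v'$. For a constant 3-form $\eta$ we have
\begin{equation}
\label{e:prism}
\begin{gathered}
\partial\Delta(v,v')=T(v)+T(v')+T(-v-v'), \\
\int_{\Delta(v,v')*T(v'')}\eta=\tfrac12\,\eta(v,v',v'').
\end{gathered}
\end{equation}

Let $\vol$ be the constant volume form of mass one on $M$. A chain $\beta$ of
dimension $2g$ is given by an integrable function $M \to \Z$, its
\emph{multiplicity}. The mean of this function is $\vol(\beta)=\int_\beta\vol$.
If $\partial\beta=0$ then the multiplicity is constant, and so
$\vol(\beta) \in \Z$.

\section{Reduction of Theorem~\ref{main2} to Proposition~\ref{p:integral}}

Here we state an integrality property of algebraic classes, valid for any
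lattice, and derive Theorem~\ref{main2} from it by writing down one chain.

\subsection{Vanishing tori}

\begin{definition}
A \emph{vanishing torus} is a cycle $T(u,u',y_1,\dots,y_{2n-3})$, with all
entries in $\Lambda$, such that:
\begin{itemize}
\item $u \ne 0$, $H(u,u)=0$ and $u' \in Ku$;
\item the $y_i$ are non-isotropic, and are orthogonal to $u$ and to each other.
\end{itemize}
\end{definition}

Any integral class has integer periods on cycles. Algebraic classes have integer
periods on more chains than that.

\begin{proposition}
\label{p:integral}
Let $n \ge 3$ and let $t$ be very general. Let $c$ be a $2n$-chain whose boundary
is a $\Z$-linear combination of vanishing tori. Then $\int_c\gamma \in \Z$ for
every algebraic class $\gamma \in H^{2n}(X_t(\Lambda),\Z)$.
\end{proposition}

\subsection{The lattice}
\label{s:lattice}

Let $\cO$ and $\omega$ be as in Theorem~\ref{main2}. The quadratic form $H(x,x)$
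has $4n$ variables over the maximal real subfield of $K$ and is indefinite at
every real place. By Hasse--Minkowski it is isotropic. Thus $V$ has a basis
$x_0,x_1,e_3,\dots,e_{2n}$, where $x_0$ and $x_1$ are isotropic and span a
hyperbolic plane $P$, and the $e_i$ are an orthogonal basis of $P^\perp$. Write
$e=e_3$. After scaling $x_1$ we may assume that
\begin{equation}
\label{e:kappa}
H(x_0,x_1)=\kappa, \qquad \text{where } \kappa=\frac{H(e,e)}{2(\omega-\bar\omega)} .
\end{equation}
We will prove Theorem~\ref{main2} for any such basis. Let $\Lambda$ be its
$\cO$-span.

Put $x_2=-x_0-x_1$, and for $j \in \Z/3$ put
\begin{displaymath}
p_j=x_j+2\omega x_{j+1}, \qquad q_j=2x_j+\omega x_{j+1}.
\end{displaymath}
Then $\sum p_j=\sum q_j=0$. Since $\bar\kappa=-\kappa$, each $x_j$ is isotropic
and $H(x_j,x_{j+1})=\kappa$. Therefore
\begin{displaymath}
H(p_j,p_j)=H(q_j,q_j)=2\kappa(\bar\omega-\omega)=-H(e,e).
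\end{displaymath}
So the twelve vectors $p_j+e$, $q_j+e$, $x_j$ and $\omega x_j$ are isotropic.

\subsection{The chain}

Let $N=P \oplus Ke$, and let $M_N \subset M$ be the corresponding subtorus. Let
$\delta$ be the determinant on $N$ in the basis $x_0,x_1,e$. We view it as a
constant 3-form on $M_N$ with values in $K \otimes \R$. Abbreviate
$T(u,\omega u)$ to $T_u$.

\begin{lemma}
\label{l:chain}
There is a 3-chain $c_0$ in $M_N$ such that
\begin{gather*}
\partial c_0=\sum_{j \in \Z/3}
\big(T_{p_j+e}-T_{q_j+e}+3T_{x_j}-3T_{\omega x_j}\big), \\
\int_{c_0}\delta \equiv \tfrac12\,\omega(1+\omega)^3 \pmod{\cO}.
\end{gather*}
\end{lemma}

\begin{proof}
Write $z \sim z'$ if $z-z'$ bounds a chain in $M_N$ on which $\delta$ has
integral zero. The form $\delta$ vanishes on every $K$-plane. So $z \sim z'$
whenever $z$ and $z'$ are homologous inside the subtorus of a $K$-plane. For
non-zero $p \in P \cap \Lambda$, the plane $Kp+Ke$ gives
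\begin{equation}
\label{e:one}
T_{p+e} \sim T_p+T(p,\omega e)-T(\omega p,e)+T_e .
\end{equation}
In $\bw^2_\Z\Lambda$ we have
\begin{displaymath}
p_j \wedge \omega p_j-q_j \wedge \omega q_j
=-3\,x_j \wedge \omega x_j+3\,\omega x_{j+1} \wedge \omega^2x_{j+1},
\end{displaymath}
since the cross terms cancel. Hence the plane $P$ gives
\begin{equation}
\label{e:two}
\sum_j\big(T_{p_j}-T_{q_j}+3T_{x_j}-3T_{\omega x_j}\big) \sim 0 .
\end{equation}
By \eqref{e:one} and \eqref{e:two}, the cycle in the statement is
$\sim z_p-z_q$, where
\begin{displaymath}
z_p=\sum_j\big(T(p_j,\omega e)-T(\omega p_j,e)\big)
\end{displaymath}
and $z_q$ is defined in the same way. By \eqref{e:prism}, $z_p$ is the boundary of
\begin{displaymath}
\Delta(p_0,p_1)*T(\omega e)-\Delta(\omega p_0,\omega p_1)*T(e),
\end{displaymath}
and the integral of $\delta$ over this chain is
$\frac12(\omega-\omega^2)\,\delta(p_0,p_1,e)$. The same holds for $z_q$. Now
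\begin{displaymath}
\delta(p_0,p_1,e)=1-2\omega+4\omega^2, \qquad
\delta(q_0,q_1,e)=4-2\omega+\omega^2 .
\end{displaymath}
We obtain $c_0$ with $\int_{c_0}\delta=\frac32(\omega-\omega^2)(\omega^2-1)$.
This is congruent to $\frac12\omega(1+\omega)^3$ modulo $\cO$.
\end{proof}

\begin{lemma}
Proposition~\ref{p:integral} implies Theorem~\ref{main2}.
\end{lemma}

\begin{proof}
Let $a \in \cO$ be non-zero and put $c=c_0*T(ae_4,e_5,\dots,e_{2n})$. The
boundary of $c$ is a combination of vanishing tori, and
\begin{displaymath}
\int_c\lambda \circ \det=\lambda\Big(a\int_{c_0}\delta\Big)
\equiv \tfrac12\,\lambda\big(a\,\omega(1+\omega)^3\big) \pmod{\Z}.
\end{displaymath}
It remains to check that products of divisor classes integrate to zero on $c$.

Since $t$ is very general, a divisor class $\eta$ on $X_t(\Lambda)$ has type
$(1,1)$ on all of $D$. By Lemma~\ref{l:inv} it is fixed by $G$. It is therefore a
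combination of the pairings between $V_\sigma$ and $V_{\bar\sigma}$. So
$\eta(x,y)=0$ whenever $H(x,y)=0$. The chain $c$ lies in the subtorus with
tangent space
\begin{displaymath}
N_\R \oplus \R ae_4 \oplus \R e_5 \oplus \dots \oplus \R e_{2n},
\end{displaymath}
and $\eta(e_{2n},\cdot)$ vanishes on this space. As $T(e_{2n})$ is a factor of
$c$, every product of such forms vanishes on $c$.
\end{proof}

\section{Reduction of Proposition~\ref{p:integral} to Proposition~\ref{p:h}}

We next express $\int_c\gamma$ modulo $\Z$ as a sum of terms, one for each torus
in the boundary of $c$. From here on $\Lambda$ is arbitrary, $n \ge 3$ and
$m=g-n$.

\subsection{Harmonic volume}

Let $Y$ be a closed oriented manifold of dimension $2m$ and let $f:Y \to M$ be
smooth. We regard $Y$ as a cycle in $M$. Its Poincar\'e dual is the constant
$2n$-form
\begin{displaymath}
\gamma(v)=\int_Yf^*\iota_v\vol, \qquad v \in \bw^{2n}V_\R,
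\end{displaymath}
where $\iota_v$ denotes contraction. By Fubini's theorem,
\begin{equation}
\label{e:fubini}
\vol(c*Y)=\int_c\gamma \qquad \text{for every $2n$-chain $c$.}
\end{equation}

Let $T=T(v_1,\dots,v_{2n-1})$ have class $w$. Call $T$ \emph{null} for $\gamma$
if $\gamma(y \wedge w)=0$ for all $y \in V_\R$. The integral of $\iota_y\vol$
over $T*Y$ is $\gamma(y \wedge w)$, and the homology of $M$ has no torsion. So if
$T$ is null then $T*Y=\partial\beta$ for some $2g$-chain $\beta$.

\begin{definition}
In this situation the \emph{harmonic volume} is
$h(T,f)=\vol(\beta) \in \R/\Z$. It does not depend on the choice of $\beta$.
\end{definition}

\begin{lemma}
\label{l:sum}
If $\partial c=\sum k_iT_i$ and each $T_i$ is null for $\gamma$, then
$\int_c\gamma \equiv \sum k_i\,h(T_i,f)$ modulo $\Z$.
\end{lemma}

\begin{proof}
Let $\partial\beta_i=T_i*Y$. The chain $c*Y-\sum k_i\beta_i$ has no boundary, so
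its volume is an integer. Now use \eqref{e:fubini}.
\end{proof}

\begin{lemma}
\label{l:collapse}
Let $T$ be a vanishing torus with class $w$. There are elements $a_s \in G$, for
$s>0$, such that $a_s(y \wedge w) \to 0$ as $s \to 0$, for every $y \in V_\R$. In
particular, $T$ is null for every $G$-invariant form.
\end{lemma}

\begin{proof}
Write $T=T(u,u',y_1,\dots,y_{2n-3})$. The orthogonal complement of the $y_i$ is
non-degenerate and contains $u$. So it contains an isotropic vector $u^*$ with
$H(u,u^*)=1$. Let $a_s$ act by $s$ on $(Ku)_\R$, by $s^{-1}$ on $(Ku^*)_\R$, and
trivially on the orthogonal complement of these. Then $a_s \in G$, while
$a_sw=s^2w$ and $a_sy=O(s^{-1})$.
\end{proof}

\subsection{Dominant families}

\begin{definition}
A \emph{dominant family} consists of:
\begin{itemize}
\item a connected complex manifold $B$ and a local biholomorphism $t:B \to D$
with dense image;
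\item a proper holomorphic submersion $\pi:\cY \to B$ of relative dimension $m$;
\item a map $f:\cY \to M$ such that $(f,t \circ \pi):\cY \to \cX$ is holomorphic;
\item actions on $B$ and $\cY$ of a subgroup $\Gamma' \subset \Gamma$ of finite
index, for which $t$, $\pi$ and $f$ are equivariant.
\end{itemize}
All the fibers $f_b:Y_b \to M$ have the same Poincar\'e dual, which we call the
\emph{class} of the family.
\end{definition}

\begin{lemma}
\label{l:spread}
For very general $t$, the class of any subvariety of $X_t(\Lambda)$ of codimension
$n$ is the class of a dominant family.
\end{lemma}

\begin{proof}
The abelian scheme over $S$ is defined over a countable algebraically closed
field $k \subset \C$. Let $t$ lie over a point of $S$ which is generic over $k$,
and let $Y \to X_t(\Lambda)$ be a resolution of the subvariety. This map is
defined over a finitely generated extension of $k(S)$. So it is one fiber of a
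smooth projective family, mapping to the abelian scheme, over a variety which is
smooth over $S$. Choose a connected locally closed subvariety $S'$ through the
given point which is \'etale over $S$. Let $B$ be the component of
$S' \times_SD$ determined by that point and $t$, and pull the family back to $B$.

The map $S' \to S$ is finite over a dense Zariski open set, and the preimage of
this set in $D$ is connected and dense. Hence $S' \times_SD$ has finitely many
components, each with dense image in $D$. Take $\Gamma'$ to be the stabilizer of
$B$.
\end{proof}

The class of a dominant family has type $(n,n)$ on an open subset of $D$. By
Lemmas~\ref{l:inv} and~\ref{l:collapse}, every vanishing torus is null for it. So
the next statement makes sense.

\begin{proposition}
\label{p:h}
Fix a dominant family and a vanishing torus $T$. Define $h:B \to \R/\Z$ by
$h(b)=h(T,f_b)$. Then:
\begin{itemize}
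\item[(a)] The function $h$ is constant.
\item[(b)] The function $h$ takes values arbitrarily close to zero.
\end{itemize}
\end{proposition}

Together (a) and (b) say that $h=0$. With Lemmas~\ref{l:sum} and~\ref{l:spread},
this proves Proposition~\ref{p:integral}. The two parts are proved in the next
two sections.

\section{Proof of Proposition~\ref{p:h}(a)}

We first locate the class of $T$ in a representation of $G$. For a tuple
$\mathbf a=(a_\sigma)$ of non-negative integers with sum $2n-1$, let
\begin{displaymath}
U(\mathbf a) \subset \bigotimes_\sigma\bw^{a_\sigma}V_\sigma \subset \bw^{2n-1}V_\C
\end{displaymath}
be the irreducible representation generated by the product of the highest weight
vectors. Call $\mathbf a$ \emph{mixed} if at least two of its entries are
non-zero. The sum of the $U(\mathbf a)$ with $\mathbf a$ mixed is stable under
complex conjugation. It is therefore the complexification of a subspace
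$U \subset \bw^{2n-1}V_\R$. Put $E=U^*$. All degrees of $E$ lie in $\frac12+\Z$.

\begin{lemma}
\label{l:inU}
The class of a vanishing torus lies in $U$.
\end{lemma}

\begin{proof}
Expand $u \wedge u' \wedge y_1 \wedge \dots \wedge y_{2n-3}$ along
$V_\C=\bigoplus V_\sigma$. The components $u_\sigma$ and $u'_\sigma$ are
proportional, so only mixed tuples occur. Consider one non-zero term, and let
$L_\sigma \subset V_\sigma$ be the span of its factors in $V_\sigma$. Any two of
the $2n-1$ vectors are orthogonal, so $L_\sigma$ lies in the annihilator of
$L_{\bar\sigma}$. Hence some Borel subgroup of $G_\C$ stabilizes all the
$L_\sigma$ at once. The term is a product of highest weight vectors for this
subgroup, and so it lies in $U(\mathbf a)$.
\end{proof}

\begin{lemma}
\label{l:kostant}
For this $E$, the complex \eqref{e:koszul} is exact for all $p \ge \frac12$.
\end{lemma}

\begin{proof}
Choose positive roots so that $\mathfrak n$ is the nilradical of a standard
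parabolic subalgebra. Consider an irreducible representation with highest weight
$\mu$. Kostant's theorem \cite[Thm.~5.14]{kostant} says that its $H^0$ is the
irreducible Levi module with highest weight $\mu$. It also says that its $H^1$ is
the sum of the irreducible Levi modules with highest weights
\begin{displaymath}
\mu-(\langle\mu,\alpha^\vee\rangle+1)\,\alpha,
\end{displaymath}
where $\alpha$ runs over the simple roots in $\mathfrak n$. In our case these are
the middle simple roots of the factors $\mathrm{SL}_{2n}$, and they have degree
$-1$. Let $-\ell$ be the degree of $\mu$. Then $H^0$ has degree $-\ell$, and
$H^1$ has degrees $-\ell+\langle\mu,\alpha^\vee\rangle+1$. So it suffices to show
that $\ell \ge \langle\mu,\alpha^\vee\rangle+\frac32$.

The constituents of $E_\C$ are again the $U(\mathbf a)$ with $\mathbf a$ mixed.
For these,
\begin{displaymath}
\ell=\tfrac12\sum_\sigma\min(a_\sigma,\,2n-a_\sigma).
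\end{displaymath}
Moreover $\langle\mu,\alpha^\vee\rangle \le 1$, and it is zero unless some
$a_\sigma$ equals $n$. If all $a_\sigma \le n$ then
$\ell=n-\frac12 \ge \frac52$. Otherwise one entry $a$ satisfies
$n<a \le 2n-2$, and the others have sum $2n-1-a<n$. Then
$\langle\mu,\alpha^\vee\rangle=0$ and $\ell=\frac12(4n-1-2a) \ge \frac32$.
\end{proof}

For $w \in U$ define a real 1-form on $B$ by integration along the fibers:
\begin{displaymath}
\psi(w)=\pi_*f^*(\iota_w\vol).
\end{displaymath}
Then $\psi$ is a closed $\Gamma'$-equivariant 1-form with values in $E$.

\begin{lemma}
\label{l:psi}
The form $\psi$ is zero.
\end{lemma}

\begin{proof}
Let $w \in U_\C$ have degree $p$ at $t(b)$. Then $\iota_w\vol$ has type
$(m+\frac12+p,\,m+\frac12-p)$ for $J_{t(b)}$. By \eqref{e:linear}, its pullback is
a form on $\cY$ which has the same type at the points of $Y_b$. So at $b$ the form
$\psi(w)$ has type $(1,0)$ if $p=\frac12$, has type $(0,1)$ if $p=-\frac12$, and
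is zero otherwise. In other words, $\psi^{1,0}$ takes values in $E^{-1/2}$ and
$\psi^{0,1}$ takes values in $E^{1/2}$.

Work locally on $B$, and write $\psi=d\nu$ for a function $\nu$ with values in
the real space $E$. Since $\bar\partial\nu$ takes values in $F^{1/2}$, the image
of $\nu$ modulo $F^{1/2}$ is holomorphic. Choose a holomorphic lift $\nu_0$ of
this image. Then $\nu_0-\nu$ is a smooth section of $F^{1/2}$, so
\begin{displaymath}
d\nu_0=\psi^{1,0}+\partial(\nu_0-\nu) \in F^{-1/2} \otimes \Omega^1 .
\end{displaymath}
Suppose that $d\nu_0 \in F^{p-1} \otimes \Omega^1$ for some $p \ge \frac12$. As
$d\nu_0$ is closed, its image in $\gr^{p-1} \otimes\, \Omega^1$ is a cocycle in
\eqref{e:koszul}. By Lemma~\ref{l:kostant}, we can subtract a holomorphic section
of $F^p$ from $\nu_0$ so that $d\nu_0 \in F^p \otimes \Omega^1$. After finitely
many steps $\nu_0$ is constant, and still $\nu_0 \equiv \nu$ modulo $F^{1/2}$.

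This constant is unique. Indeed, a constant section of $F^p$ with
$p \ge \frac12$ lies in $F^{p+1}$, by exactness of \eqref{e:koszul} at $\gr^p$,
and so it is zero by induction. The function $\nu$ is determined up to a real
constant. Hence the imaginary part of $\nu_0$ is independent of all choices. It
defines a locally constant, and thus constant, equivariant map $B \to E$. Its
value is fixed by $\Gamma'$, and so by $G$, by the Borel density theorem. As $E$
has no part of degree zero, this value is zero.

Thus $\nu-\nu_0$ is real and lies in $F^{1/2}$. Since
$F^{1/2} \cap \overline{F^{1/2}}=0$, we get $\nu=\nu_0$ and $\psi=0$.
\end{proof}

The next lemma finishes the proof of Proposition~\ref{p:h}(a), in view of
Lemmas~\ref{l:inU} and~\ref{l:psi}.

\begin{lemma}
Let $w$ be the class of $T$, and let $I$ be a smooth path in $B$ from $b_0$ to
$b_1$. Then $h(b_1)-h(b_0) \equiv \pm\int_I\psi(w)$ modulo $\Z$.
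\end{lemma}

\begin{proof}
Let $\cY_I$ be the pullback of $\cY$ to the path, regarded as a chain in $M$
through $f$. The $2g$-chain $T*\cY_I$ has boundary $\pm(T*Y_{b_1}-T*Y_{b_0})$.
Its volume is $\int_{\cY_I}f^*\iota_w\vol=\int_I\psi(w)$.
\end{proof}

\section{Proof of Proposition~\ref{p:h}(b)}

The harmonic volume is the mean of an integer-valued function. We show that this
function is nearly constant near a suitable cusp. Fix a $\Z$-basis
$v_1,\dots,v_{2g}$ of $\Lambda$, and let $w$ be the class of $T$.

\begin{lemma}
\label{l:estimate}
There is a constant $C$ such that, for all $b \in B$, the distance from $h(b)$ to
zero in $\R/\Z$ is at most $C\sum_j\|v_j \wedge w\|_{t(b)}$.
\end{lemma}

\begin{proof}
Let $\partial\beta=T*Y_b$, and let $\varphi:M \to \Z$ be the multiplicity of
$\beta$. For $v \in V_\R$ put
\begin{displaymath}
A(v)=\int_{Y_b}\big|f_b^*\,\iota_{v \wedge w}\vol\big| .
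\end{displaymath}
Let $\chi$ be a smooth function on $M$. Since
$d(\chi\,\iota_v\vol)=(\partial_v\chi)\vol$, Stokes' theorem gives
\begin{displaymath}
\Big|\int_M\varphi\,\partial_v\chi\;\vol\Big|
=\Big|\int_{T*Y_b}\chi\,\iota_v\vol\Big| \le A(v)\,\sup|\chi| .
\end{displaymath}
Apply this to the translates of $\chi$ along $v$ and integrate. We find
\begin{displaymath}
\|\varphi(\cdot-sv)-\varphi\|_{L^1} \le A(v) \qquad \text{for } 0 \le s \le 1 .
\end{displaymath}
Every $z \in M$ has the form $\sum s_jv_j$ with $0 \le s_j \le 1$. Hence
$\|\varphi(\cdot-z)-\varphi\|_{L^1} \le \sum_jA(v_j)$. Averaging over $z$ gives
\begin{displaymath}
\|\vol(\beta)-\varphi\|_{L^1} \le \sum_jA(v_j).
\end{displaymath}
As $\varphi$ takes integer values, the left side is at least the distance from
$\vol(\beta)$ to $\Z$.

It remains to bound $A(v)$. Put $t=t(b)$. The map $f_b$ is holomorphic, so the
Riemannian volume of its image, counted with multiplicity, is
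$\int_{Y_b}f_b^*\theta^m/m!$. Therefore
\begin{displaymath}
A(v) \le \|\iota_{v \wedge w}\vol\|_t\int_{Y_b}\frac{f_b^*\theta^m}{m!}
=\|v \wedge w\|_t\,\|\vol\|_t\int_{Y_b}\frac{f_b^*\theta^m}{m!}.
\end{displaymath}
The last integral depends only on the class of the family. The norm $\|\vol\|_t$
does not depend on $t$, because the Riemannian volume form is $\theta^g/g!$ for
every $t$.
\end{proof}

Now fix $t_0 \in D$ and take $a_s$ as in Lemma~\ref{l:collapse}. Then
\begin{displaymath}
\sum_j\|v_j \wedge w\|_{a_s^{-1}t_0}=\sum_j\|a_s(v_j \wedge w)\|_{t_0} \to 0
\qquad \text{as } s \to 0 .
\end{displaymath}
So the continuous function $t \mapsto \sum_j\|v_j \wedge w\|_t$ has infimum zero
on $D$, and hence on the dense image of $B$. By Lemma~\ref{l:estimate},
Proposition~\ref{p:h}(b) follows. This completes the proof of
Theorems~\ref{main} and~\ref{main2}.

\appendix
\section{Proof of Theorem~\ref{main3}}

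Let $\zeta$ be a primitive cube root of unity, let $K=\Q(\zeta)$ and let
$R=\Z_{(2)}[\zeta]$. Let $\tilde C \to C$ be a connected \'etale cyclic triple
cover of a curve of genus 4, so that $\tilde C$ has genus 10. Its Prym variety
$X$ is a sixfold of Weil type with an action of $\Z[\zeta]$. The natural map
$X \times JC \to J\tilde C$ is an isogeny whose degree is a power of 3. It pulls
the principal polarization $\tilde\theta$ back to $\theta_X+3\theta_C$.

We use the theorem of Faber that these Prym varieties are dense in their
9-dimensional family of sixfolds of Weil type \cite{faber}; see also
\cite{schoen2}. The cycle in the next proof is Schoen's \cite{schoen1}. We only
check that it loses no factor of 2.

\begin{lemma}
\label{l:schoen}
Every integral Weil class on $X$ has an algebraic odd multiple.
\end{lemma}

\begin{proof}
The group $(\Z/3)^6 \rtimes S_6$ acts on $\tilde C^6$ with quotient the symmetric
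power $C^{(6)}$. Let $\Sigma$ be the quotient by the kernel of the sum map to
$\Z/3$. Then $\Sigma \to C^{(6)}$ is an \'etale triple cover, and
$\rho:\tilde C^{(6)} \to \Sigma$ has degree $3^5$. The canonical system
$|K_C| \cong \mathbb P^3$ has normal bundle $\Omega^1(1)$ in $C^{(6)}$, and so has
self-intersection $-1$. Its preimage in $\Sigma$ consists of three disjoint copies
$Q_0,Q_1,Q_2$. The class $z=\sum\zeta^j[Q_j]$ therefore satisfies
$\rho^*z \cdot \rho^*\bar z=-3^6$.

The pullback of $z$ to $\tilde C^6$ is fixed by $S_6$, and each factor $\Z/3$ acts
on it by the same non-trivial character. The corresponding eigenspace of
$H^*(\tilde C,R)$ lies in $H^1$ and is free of rank 6. Choose a basis
$b_1,\dots,b_6$ for it. The pullback of $z$ is then $r$ times the alternating sum
of the tensors $b_{i_1} \otimes \dots \otimes b_{i_6}$, for some $r \in R$. This
sum is the pullback of $\varepsilon=b_1 \wedge \dots \wedge b_6$ from $J\tilde C$.
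So, modulo torsion, $\rho^*z=r\,u^*\varepsilon$, where
$u:\tilde C^{(6)} \to J\tilde C$ is the Abel--Jacobi map. Thus $r\bar r$ divides
$3^6$, and $r$ is a unit.

By Poincar\'e's formula,
$u_*\rho^*z=r\,\varepsilon \cdot \tilde\theta^4/4!$. Pull this back to
$X \times JC$ and push it forward to $X$. The result is $3^4r\,\varepsilon|_X$. So
$\varepsilon|_X$ and its conjugate are $R$-linear combinations of algebraic
classes. They form a basis of the Weil classes in $H^6(X,R)$. Since $R$ is free
over $\Z_{(2)}$, the lemma follows.
\end{proof}

Let $\Lambda_0=H_1(X,\Z)$, with the hermitian form $H_0$ given by
$\theta_X=\Tr(H_0/\sqrt{-3})$. This lattice is unimodular away from 3, and 3 is a
norm from $K$. So $H_0$ is split, and we may identify
$(\Lambda_0 \otimes \Q,H_0)$ with $(V,H)$.

In \S\ref{s:lattice} take $\cO=\Z[\zeta]$ and $\omega=\zeta$. Since $H$ is split,
we may choose $e_3,e_4,e_5,e_6$ with $H(e_i,e_i)$ equal to $-2,2,1,-1$
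respectively. Let $\Lambda$ be the resulting lattice and put
\begin{displaymath}
\Lambda'=\Lambda+\cO \cdot \tfrac12(e_3+e_4).
\end{displaymath}
By \eqref{e:kappa}, $\kappa$ is a unit at 2, and so $\Lambda'$ is unimodular at 2.
Unimodular hermitian lattices of the same rank over the unramified quadratic
extension of $\Z_2$ are isometric \cite{jacobowitz}. By weak approximation, some
isometry of $(V,H)$ carries $\Lambda' \otimes \Z_2$ to $\Lambda_0 \otimes \Z_2$.
By Faber's theorem, for very general $t$ there is thus a $K$-linear isogeny of
odd degree from $X_t(\Lambda')$ to a Prym variety as above. Lemma~\ref{l:schoen}
now gives Theorem~\ref{main3}(a).

The values of $\det$ on $\Lambda'$ generate $\frac12\cO$. So the integral Weil
classes on $X_t(\Lambda')$ pull back to exactly twice the integral Weil classes on
$X_t(\Lambda)$. This gives the ``if'' direction of Theorem~\ref{main3}(b). The
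``only if'' direction is Theorem~\ref{main2}, since $\zeta(1+\zeta)^3$ is a unit.

\end{document}
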